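\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[text={450pt,575pt},headheight=9pt,centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
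\newcommand{\sS}{\mathsf S}\newcommand{\sV}{\mathsf V}\newcommand{\sT}{\mathsf T}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Def}{\operatorname{Def}}\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cone}{\operatorname{cone}}\newcommand{\spn}{\operatorname{span}}
\newcommand{\St}{\operatorname{St}}\newcommand{\inte}{\operatorname{int}}
\title[Canonical modifications and toric smoothings]{Canonical modifications and smoothings of toric singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $X$ be an affine normal toric variety that is smooth in codimension
two, and let $Y\to X$ be the small modification on which the canonical
divisor is ample. We prove that every deformation of $X$, with no
restriction on its degrees, is the blow-down of a deformation of $Y$.
We then classify the smoothable isolated toric singularities and their
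smoothing components in every dimension $n\ge3$. For $n\ge4$, a smoothing
exists exactly when the cone has a unimodular stacked triangulation in
which no wall has normal bundle $\cO(-1)^{n-1}$. The miniversal base is
then smooth, and the Milnor fibre is homotopy equivalent to a bouquet of
two-spheres. For $n=3$, the smoothing components are given by Minkowski
decompositions of the polygons that define the affine charts of $Y$.
\end{abstract}
\maketitle

\section{Introduction}

Two basic questions about a singularity are whether it can be smoothed
and, if so, in how many ways. The answers govern which singular varieties
occur as limits of smooth ones; see \cite{Hartshorne,Pinkham,KSB}.
For a toric singularity, one would like to read both answers from its cone.

For isolated toric singularities this has been achieved in two classical
situations. A toric surface singularity is always smoothable
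\cite{ArtinBrieskorn}, and Koll\'ar and Shepherd-Barron \cite{KSB} matched
the components of its versal base with certain partial resolutions on which
the canonical divisor is ample. In dimension at least three, Altmann
\cite{AltmannMinkowski} proved that an isolated $\Q$-Gorenstein toric
singularity is rigid unless it is a Gorenstein threefold. In that remaining
case he described the components by Minkowski decompositions of a polygon
\cite{AltmannVersal}.

Without the $\Q$-Gorenstein hypothesis, nonrigid isolated toric
singularities exist in every dimension, and $T_X^1$ is usually spread over
many degrees. Altmann--Kastner \cite{AltmannKastner} and
Altmann--Constantinescu--Filip \cite{ACF} constructed versal families in one
degree under additional assumptions. Filip \cite{Filip} recently treated
every affine toric variety and every primitive degree $m$. He constructed
the universal equivariant family in the degrees $-jm$, $j\ge1$, and indexed
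its reduced components by Minkowski decompositions of the slice of the cone
at height one. These families do not decide smoothability:
Example~\ref{ex:smoothing} gives, in each dimension $n\ge3$, a smoothable
isolated singularity that none of them smooths. The interaction of different
degrees has been studied for non-isolated Gorenstein threefolds
\cite{CFP,FilipLaurent} and for locally trivial deformations
\cite{IltenTuro,IltenRobins}, where it already produces reducible and
nonreduced bases. We know of no earlier smoothability criterion for general
isolated toric singularities of dimension at least four.

In this paper we work with all degrees at once. We show that, in the absence
of singularities in codimension two, a single toric modification carries all
deformations. We then determine when a deformation of this modification has
a smooth affine general fibre.

Let $N$ be a lattice of rank $n$ with dual $M$, and let
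$\sigma\subset N_\R$ be an $n$-dimensional strongly convex rational
polyhedral cone. Put $X=\Spec\C[\sigma^\vee\cap M]$, and denote its
torus-fixed point by $0$. For a cone $\tau$, let $\tau(1)$ be its set of
primitive ray generators. The cones over the bounded faces of
\[
 \Gamma=\conv\sigma(1)+\sigma
\]
form a fan $\Sigma$ with support $\sigma$ and with the same rays as $\sigma$.
The morphism $\pi:Y=X_\Sigma\to X$ contracts no divisor, and $K_Y$ is
$\Q$-Cartier and ample. Hence
\[
 Y=\Proj R(X),\qquad R(X)=\bigoplus_{r\ge0}H^0(X,\cO_X(rK_X)).
\]
We call $Y$ the \emph{small canonical modification} of $X$.

For a variety $W$, let $\Def^W$ be its deformation functor on local Artinian
$\C$-algebras with residue field $\C$, and let $\Theta_W$ be its sheaf of
derivations. If $W$ is toric, let $W^\circ$ be the union of the orbits of
codimension at most two, and let $\Def_\circ^W\subset\Def^W$ consist of the
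deformations that are locally trivial on $W^\circ$. Thus
$\Def_\circ^W=\Def^W$ when $W$ is smooth in codimension two. The
\emph{canonical algebra} of a deformation $\cX$ of $X$ over $A$ is
\[
 R(\cX)=\bigoplus_{r\ge0}H^0\bigl(\mathcal U,\omega_{\mathcal U/A}^{\otimes r}\bigr),
\]
where $\mathcal U$ is the restriction of $\cX$ to the union of the orbits of
codimension at most one.

A triangulation of $\sigma$ is \emph{stacked} if it has no new rays and all
its cones of codimension at least two lie in the boundary of $\sigma$.
A \emph{wall} is a cone of codimension one not contained in the boundary.
In a unimodular triangulation, a wall $\cone(y_1,\ldots,y_{n-1})$ and the
remaining generators $x,x'$ of the two adjacent cones satisfy a relation
\begin{equation}\label{eq:wall}
 x+x'=a_1y_1+\cdots+a_{n-1}y_{n-1}.
\end{equation}
The corresponding curve has normal bundle $\bigoplus_j\cO(-a_j)$ and
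canonical degree $\sum_ja_j-2$.

Section~\ref{sec:cohomology} compares the cohomology of the tangent sheaves
of $Y^\circ$ and $X^\circ$ by a convexity argument.
Section~\ref{sec:lifting} shows that no obstruction on $Y^\circ$ is lost on
$X^\circ$, which allows us to lift deformations to all orders. In
Section~\ref{sec:stacked} we find line bundles whose higher cohomology
survives in every deformation unless the fan is stacked.
Section~\ref{sec:components} constructs the smoothings by showing that the
exceptional curves disappear in a general deformation.

Our first result holds for every cone $\sigma$.

\begin{theorem}\label{thm:lifting}
Blowing down defines an isomorphism of functors
$\Def_\circ^Y\xrightarrow{\sim}\Def_\circ^X$.
For $\cX\in\Def_\circ^X(A)$, the algebra $R(\cX)$ is flat over $A$,
it satisfies $R(\cX)\otimes_A\C=R(X)$, and the corresponding deformation of
$Y$ is $\Proj R(\cX)$. If $X$ is smooth in codimension two, this applies to
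every deformation of $X$.
\end{theorem}

The next two results classify smoothings. A \emph{smoothing component} is an
irreducible component of the reduced miniversal base whose general fibre is
smooth.

\begin{theorem}\label{thm:higher}
Let $X$ have an isolated singularity, and let $n\ge4$. The following
conditions are equivalent.
\begin{enumerate}
\item[(a)] $X$ is smoothable.
\item[(b)] The cone $\sigma$ has a unimodular stacked triangulation in which
no wall relation \eqref{eq:wall} has $a_1=\cdots=a_{n-1}=1$.
\item[(c)] $Y$ is smooth, $\dim\pi^{-1}(0)\le1$, and $K_Y\cdot C\ge n-2$ for
every curve $C\subset\pi^{-1}(0)$.
\end{enumerate}
When they hold, the triangulation in \textup{(b)} is $\Sigma$, and the
miniversal base is smooth of dimension $h^1(Y,\Theta_Y)$. In particular,
there is exactly one smoothing component. Every one-parameter smoothing has
a simultaneous small resolution without base change, and its Milnor fibre is
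homotopy equivalent to a bouquet of $|\sigma(1)|-n$ two-spheres.
\end{theorem}

\begin{theorem}\label{thm:three}
Let $X$ have an isolated singularity, and let $n=3$. Then $X$ is smoothable
if and only if every bounded facet of $\Gamma$ lies at lattice distance one
from the origin, has primitive edges, and is a Minkowski sum of primitive
segments and unimodular triangles. In that case the smoothing components
correspond bijectively to the choices of such a decomposition for each
bounded facet, up to order and translation of the summands.
\end{theorem}

Theorem~\ref{thm:lifting} is a higher-dimensional counterpart of the theorem
of Koll\'ar and Shepherd-Barron, with one modification serving all components
and all nonreduced bases. It says that the reflexive powers
$\omega^{[r]}$, $r\ge0$, commute with base change, although $X$ need not be
$\Q$-Gorenstein. For general deformations of toric surfaces this fails
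\cite{AltmannKollar}. Theorem~\ref{thm:higher} shows in particular that, for
$n\ge4$, the cross-section of a smoothable cone with an isolated singularity
is a stacked polytope. For non-isolated singularities we obtain a necessary
condition for smoothability (Corollary~\ref{cor:small}), but no
classification.

\section{The cohomology of the tangent sheaf}\label{sec:cohomology}

In this section we prove the vanishing theorem on which the lifting of
deformations rests. Standard facts about toric varieties are taken from
\cite{CLS}.

A function on a fan with convex support is \emph{strictly convex} if it is
convex, linear on each cone, and affine on a segment only when that segment
lies in one cone. Let $\psi:\sigma\to\R$ be the function that is linear on
the cones of $\Sigma$ and equals $1$ on $\sigma(1)$. By the definition of
$\Sigma$, the function $-\psi$ is strictly convex. Let $\Sigma_0$ be the fan
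of faces of $\sigma$ of dimension at most two. These faces are not
subdivided, so $\Sigma_0\subset\Sigma$ and $X^\circ\subset Y^\circ$.

\begin{example}\label{ex:star}
Let $e_1,\ldots,e_n$ be a basis of $N$, with $n\ge3$, and put
\[
 x_i=2\sum_{j\ne i}e_j-e_i,\qquad
 \sigma=\cone(e_1,\ldots,e_n,x_1,\ldots,x_n).
\]
The cone $\cone(e_1,\ldots,e_n)$ and the $n$ cones
$\cone(x_i,e_j:j\ne i)$ are unimodular and form a fan. Its boundary consists
of the cones $\cone(x_i,e_k:k\ne i,j)$ for $i\ne j$. The form
$2e_i^*+e_j^*$ vanishes on such a cone and is positive on all other
generators. Hence the support of the fan is $\sigma$, and $X$ has an
isolated singularity. The wall relations are
$e_i+x_i=2\sum_{j\ne i}e_j$, so the canonical divisor is ample and the fan
is $\Sigma$. The fibre $\pi^{-1}(0)$ consists of $n$ curves
$C_1,\ldots,C_n$ through one point, each with normal bundle
$\cO(-2)^{n-1}$.
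\end{example}

\subsection{A complex in each degree}

Fix $m\in M$. Call a cone $\tau$ \emph{positive} if $m(v)\ge1$ for all
$v\in\tau(1)$; the zero cone is positive. Put
\[
 V_\tau=\spn_\C\{v\in\tau(1):m(v)=1\}\subset N_\C.
\]
Let $\Delta$ be a fan, or the complement of a subfan in a fan, and orient its
cones. With sums running over the positive $p$-dimensional cones of
$\Delta$, set
\[
 \sS_m^p(\Delta)=\bigoplus_\tau\C,\qquad
 \sV_m^p(\Delta)=\bigoplus_\tau V_\tau,\qquad
 \sT_m^p(\Delta)=\bigoplus_\tau N_\C/V_\tau.
\]
The cellular coboundary $d$ makes these into complexes, and we have an exact
sequence
\begin{equation}\label{eq:sequence}
 0\longrightarrow\sV_m(\Delta)\longrightarrow\sS_m(\Delta)\otimes N_\C
 \longrightarrow\sT_m(\Delta)\longrightarrow0.
\end{equation}
The complex $\sT_m$ is a version of the one introduced by Altmann
\cite{AltmannObstructions}; see also \cite{AltmannSletsjoe}.

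\begin{lemma}\label{lem:complex}
For a simplicial fan $\Delta$, there are isomorphisms
$H^p(X_\Delta,\Theta)(-m)\simeq H^p(\sT_m(\Delta))$, compatible with
restriction to subfans.
\end{lemma}
\begin{proof}
The vector fields of degree $-m$ on the torus are $\chi^{-m}\partial_w$,
$w\in N_\C$, where $\partial_w\chi^u=u(w)\chi^u$. For $w\ne0$, such a field
is regular along the divisor $D_v$ exactly when $m(v)\le0$, or $m(v)=1$ and
$w\in\C v$.

Let $\tau\in\Delta$, and extend $\tau(1)$ to a basis of $N_\C$. For a basis
vector $w$, let $J_w$ be the set of $v\in\tau(1)$ with $m(v)\ge1$, with $w$
removed if $m(w)=1$. The complex $\sT_m$ of the fan of faces of $\tau$ is the
direct sum over $w$ of the augmented cochain complexes of the simplices with
vertex sets $J_w$. Such a summand is acyclic unless $J_w=\varnothing$, which
means that $\chi^{-m}\partial_w$ is regular on $X_\tau$. Thus this complex
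resolves $H^0(X_\tau,\Theta)(-m)$.

Regard $\Delta$ as a finite topological space whose open sets are the
subfans. We have shown that $\Delta'\mapsto\sT_m(\Delta')$ is a flabby
resolution of the sheaf $\Delta'\mapsto H^0(X_{\Delta'},\Theta)(-m)$. Since
the charts $X_\tau$ are affine, this sheaf has cohomology
$H^p(X_\Delta,\Theta)(-m)$.
\end{proof}

\subsection{A vanishing theorem}

\begin{lemma}\label{lem:convex}
Let $\Delta$ be a fan in a real vector space of dimension $q$, with convex
$q$-dimensional support $Q$. Let $g:Q\to\R$ be convex and linear on each
cone. Assume that $Q$ is strongly convex or that $g$ is strictly convex.
Let $\sS(\Delta,g)$ be the cellular cochain complex on the cones $\tau$ that
meet $\inte Q$ and satisfy $g>0$ on $\tau\setminus\{0\}$.
If $g>0$ on $Q\setminus\{0\}$, its cohomology is $\C$, placed in degree $q$.
Otherwise it is acyclic.
\end{lemma}
\begin{proof}
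For $\gamma\in\Delta$, let $\St(\gamma)\subset Q$ be the open star, that is,
the union of the relative interiors of the cones containing $\gamma$.
Choose a generator of each ray, let $I$ be the set of generators $v$ with
$g(v)\le0$, and put $O=\bigcup_{v\in I}\St(v)$. The complex computes
$H_c^\bullet(\inte Q\setminus O,\C)$. This proves the assertion when
$I=\varnothing$.

Suppose $I\ne\varnothing$. Either hypothesis implies that the convex cone
$B=\{g\le0\}$ contains no line, so $B\setminus\{0\}$ is nonempty and convex.
It is contained in $O$. An intersection $\St(v_1)\cap\cdots\cap\St(v_k)$ with
$v_i\in I$ is either empty or equal to $\St(\gamma)$, where $\gamma$ is the
smallest cone containing the $v_i$. In the latter case
$v_1+\cdots+v_k$ lies in $B$ and in the relative interior of $\gamma$, and
both $\St(\gamma)$ and $\St(\gamma)\cap B$ are star-shaped about this point.
The nerve theorem therefore shows that $O$ and $B\setminus\{0\}$ are homotopy
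equivalent, so $O$ is contractible.

Since $O$ is a topological manifold with boundary, its interior
$O\cap\inte Q$ is also contractible. By Poincar\'e duality, the map
$H_c^\bullet(O\cap\inte Q)\to H_c^\bullet(\inte Q)$ is an isomorphism.
Hence $H_c^\bullet(\inte Q\setminus O)=0$.
\end{proof}

For a subdivision $\Delta$ of $\sigma$ and a face $\phi\preceq\sigma$, let
$\Delta[\phi]$ be the set of cones whose relative interiors lie in the
relative interior of $\phi$. Fix a projective simplicial refinement $\Sigma'$
of $\Sigma$ with no new rays \cite[Proposition~11.1.7]{CLS}, and put
$Y'=X_{\Sigma'}$.

\begin{proposition}\label{prop:vanishing}
Let $\phi\preceq\sigma$ have dimension $q$, and let $m\in M$. Then
\begin{enumerate}
\item[(a)] $H^p(\sT_m(\Sigma[\phi]))=0$ for $p\le q-1$;
\item[(b)] $H^p(\sT_m(\Sigma'[\phi]))=0$ for $p\le q-2$.
\end{enumerate}
\end{proposition}
\begin{proof}
For both fans, Lemma~\ref{lem:convex} with $Q=\phi$ and $g=m$ gives
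$H^p(\sS_m)=0$ for $p<q$. By \eqref{eq:sequence}, it suffices to show that
$H^p(\sV_m)=0$ for $p<q$ in both cases, and that
\begin{equation}\label{eq:top}
 H^q(\sV_m)\longrightarrow H^q(\sS_m)\otimes N_\C
\end{equation}
is injective in case (a).

We first treat (a). The function $g=m-\psi$ is strictly convex. It is
nonnegative on each positive cone $\tau$, so it vanishes there on a face
$\gamma(\tau)$, and $V_\tau=\spn_\C\gamma(\tau)$. Filter $\sV_m$ by
$\dim\gamma(\tau)$. The associated graded complex has one summand for each
nonzero cone $\gamma\subset\phi$ of $\Sigma$ on which $g$ vanishes.
Let $\Delta_\gamma$ be the quotient fan formed by the cones of $\Sigma$ in
$\phi$ that contain $\gamma$. Its support is the image of $\phi$ in
$\spn\phi/\spn\gamma$, and $g$ induces a strictly convex function $\bar g$ on
it. A cone $\tau\supset\gamma$ is positive with $\gamma(\tau)=\gamma$ exactly
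when $\bar g>0$ on $(\tau/\gamma)\setminus\{0\}$. The summand for $\gamma$ is
therefore
\[
 \spn_\C\gamma\otimes\sS(\Delta_\gamma,\bar g)[-\dim\gamma].
\]
By Lemma~\ref{lem:convex}, its cohomology is concentrated in degree $q$.
This proves the vanishing of $H^p(\sV_m)$ for $p<q$.

Suppose the summand for $\gamma$ is not acyclic. Then $g>0$ on
$\tau\setminus\gamma$ for every cone $\tau$ of $\Sigma$ with
$\gamma\subset\tau\subset\phi$. A relative interior point of $\gamma$ is thus
a local minimum of $g$. Strict convexity gives $g\ge0$ on $\phi$, with
equality exactly on $\gamma$. Hence $\gamma$ is unique and
$\dim H^q(\sV_m)=\dim\gamma$. Moreover $m\ge\psi>0$ on $\phi\setminus\{0\}$,
so summation over the $q$-dimensional cones identifies the target of
\eqref{eq:top} with $N_\C$. The image contains $\spn_\C\gamma$, and therefore
\eqref{eq:top} is injective.

For (b), all cones are simplicial, so $\sV_m$ is a direct sum over the
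$v\in\phi(1)$ with $m(v)=1$. The summand for $v$ is the cochain complex on the
positive cones of $\Sigma'[\phi]$ containing $v$. Since $v$ spans an extremal
ray of $\sigma$, there is a $u\in M$ that vanishes on $v$ and is positive on
the rest of $\sigma(1)$. For small $\varepsilon>0$, the convex function
\[
 g=m-\psi+\varepsilon u
\]
vanishes on $v$, and it is positive on another generator $v'$ exactly when
$m(v')\ge1$. The summand is thus $\sS(\Delta_v,\bar g)[-1]$, where $\Delta_v$
is now the quotient fan of $\Sigma'$. Its support is strongly convex, again
because $v$ is extremal. Lemma~\ref{lem:convex} completes the proof.
\end{proof}

\begin{corollary}\label{cor:relative}
We have $H^p(\sT_m(\Sigma\setminus\Sigma_0))=0$ for $p\le2$. If all
three-dimensional faces of $\sigma$ are simplicial, the same holds for
$\Sigma'\setminus\Sigma_0$.
\end{corollary}
\begin{proof}
Filter by the dimension of the smallest face $\phi$ of $\sigma$ containing a
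cone. Only faces with $\dim\phi\ge3$ occur, so
Proposition~\ref{prop:vanishing} applies. In the second assertion, use part
(a) when $\dim\phi=3$, since then $\Sigma'[\phi]=\Sigma[\phi]$.
\end{proof}

\begin{remark}
Proposition~\ref{prop:vanishing}(a) is a dual form of the
Bott--Danilov--Steenbrink vanishing theorem for one-forms twisted by the
ample divisor $K_Y$. The idea of comparing the deformations of a singularity
and of a modification through the local cohomology of the tangent sheaf
comes from the surface case; see Wahl \cite{Wahl}.
\end{remark}

\section{Lifting deformations to the canonical modification}\label{sec:lifting}

In this section we prove Theorem~\ref{thm:lifting}. We begin by recalling
three standard facts.

First, a sheaf of Lie algebras $\mathfrak g$ defines a deformation functor
through \v Cech cocycles with values in
$\exp(\mathfrak g\otimes\mathfrak m_A)$. Its tangent space is
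$H^1(\mathfrak g)$, and its obstructions lie in $H^2(\mathfrak g)$. For
$\mathfrak g=\Theta_W$, it is the functor of locally trivial deformations of
$W$. A morphism of such functors is smooth, and in particular surjective,
provided it is surjective on tangent spaces and an obstruction class vanishes
whenever its image does. See \cite[Section~2]{IltenRobins} and
\cite[Section~2.3]{Sernesi}.

Second, let $\mathcal F$ be an $A$-flat sheaf on a deformation of $W$, with
reduction $F$. Then
\begin{equation}\label{eq:flat}
 H^1(W,F)=0\quad\Longrightarrow\quad
 H^0(\mathcal F)\text{ is $A$-flat and }H^0(\mathcal F)\otimes_A\C=H^0(F).
\end{equation}
Indeed, the hypothesis makes $E\mapsto H^0(\mathcal F\otimes_AE)$ an exact
functor on finite $A$-modules.

Third, a toric variety $W$ is Cohen--Macaulay and $W\setminus W^\circ$ has
codimension at least three. Hence restriction gives
$\Def^W\simeq\Def^{W^\circ}$; see \cite[Part~I, Section~9]{ArtinLectures} or
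\cite[Appendix~A]{IltenRobins}. Thus $\Def_\circ^W$ is the functor defined by
$\Theta_{W^\circ}$.

\subsection{Obstructions in codimension three}

The map $H^2(Y^\circ,\Theta)\to H^2(X^\circ,\Theta)$ is usually not
injective. We therefore determine the degrees in which obstructions actually
occur.

\begin{lemma}\label{lem:local}
Let $\beta\in\Sigma$ be three-dimensional.
\begin{enumerate}
\item[(a)] We have $H^1(X_\beta^\circ,\Theta)(-m)=0$ unless $m=1$ on
$\beta(1)$.
\item[(b)] The degree $-m$ part of an obstruction to lifting a locally
trivial deformation of $X_\beta^\circ$ vanishes unless $m$ is constant on
$\beta(1)$ with value at least two.
\end{enumerate}
\end{lemma}
\begin{proof}
The elements of $\beta(1)$ are the vertices of a polygon $P$, on which $m$ is
an affine function. Consider \eqref{eq:sequence} for the fan of proper faces
of $\beta$. The vertices with $m\ge1$ form an arc, possibly empty or the
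whole boundary, so $H^1(\sS_m)=0$. By Lemma~\ref{lem:complex}, the space in
(a) is the kernel of $H^2(\sV_m)\to H^2(\sS_m)\otimes N_\C$.

The space $H^2(\sV_m)$ has one basis vector for each vertex $v$ with $m(v)=1$
whose two neighbours satisfy $m\ge1$. Such a vertex minimizes $m$ on $P$. If
one exists, then all cones are positive, $H^2(\sS_m)\otimes N_\C=N_\C$, and
the basis vector maps to $\pm v$. Unless $m=1$ on $P$, there are at most two
such vertices, and they are linearly independent. This proves (a).

For (b), work with sheaves on the invariant open subsets. For $k\ge1$, let
$\mathfrak g_k\subset\Theta$ be the sum of the parts of degree $-m$ over all
$m$ equal to $k$ on $\beta(1)$. Then
$[\mathfrak g_k,\mathfrak g_l]\subset\mathfrak g_{k+l}$, so
$\mathfrak g=\bigoplus_{k\ge1}\mathfrak g_k$ is a sheaf of Lie algebras. The
inclusion $\mathfrak g\subset\Theta$ is surjective on $H^1$ by (a). It is
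injective on $H^2$ because $\mathfrak g$ is a direct summand. Hence every
locally trivial deformation comes from $\mathfrak g$, and its obstructions
lie in $H^2(\mathfrak g)$. Their images in $H^2(\mathfrak g_1)$ vanish,
because $\mathfrak g_1=\mathfrak g/\bigoplus_{k\ge2}\mathfrak g_k$ is abelian
and defines an unobstructed functor.
\end{proof}

\subsection{The lifting theorem}

\begin{proposition}\label{prop:smooth}
Restriction from $Y^\circ$ to $X^\circ$ defines a smooth morphism
$\Def_\circ^Y\to\Def_\circ^X$.
\end{proposition}
\begin{proof}
The fan of $Y^\circ$ is the two-skeleton of $\Sigma$, which is simplicial.
Lemma~\ref{lem:complex} gives
\[
 H^1(Y^\circ,\Theta)(-m)=H^1(\sT_m(\Sigma)),\qquad
 H^2(Y^\circ,\Theta)(-m)=\sT_m^2(\Sigma)/d\,\sT_m^1(\Sigma).
\]
By Corollary~\ref{cor:relative}, restriction is bijective on tangent spaces.

Consider a small extension with kernel $\C$ and an obstruction class in
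$H^2(Y^\circ,\Theta)$ that vanishes on $X^\circ$. Represent its degree $-m$
part by $c\in\sT_m^2(\Sigma)$. Since $\Sigma$ and $\Sigma_0$ have the same
rays, we may subtract a coboundary and assume that $c$ vanishes on
$\Sigma_0$. We claim that $dc=0$ in $\sT_m^3(\Sigma)$. Granting this, $c$ is a
cocycle of $\sT_m(\Sigma\setminus\Sigma_0)$, so it is a coboundary by
Corollary~\ref{cor:relative}, and the proposition follows.

For a three-dimensional cone $\beta$, the entry $(dc)_\beta$ depends only on
the restriction of the class of $c$ to $X_\beta^\circ$. By
Lemma~\ref{lem:local}(b), it vanishes unless $m$ has a constant value
$k\ge2$ on $\beta(1)$. Suppose $dc\ne0$, and choose $\beta$ with
$(dc)_\beta\ne0$ and $k$ maximal. Let $\phi$ be the smallest face of $\sigma$
containing $\beta$. The function $g=m-k\psi$ is strictly convex and vanishes
on $\beta$.

We now choose a cone $\delta\supset\beta$ with $g>0$ on
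$\delta\setminus\beta$. If $\dim\phi=3$, take $\delta=\phi$; then $g$ is
positive outside $\beta$ because $\beta$ has nonempty interior in $\phi$. If
$\dim\phi\ge4$, the cones of $\Sigma$ in $\phi$ containing $\beta$ give a
complete quotient fan of positive dimension. The strictly convex function
induced by $g$ is positive on one of its rays, and we take for $\delta$ the
corresponding four-dimensional cone of $\Sigma$.

In both cases $m>k$ on $\delta(1)\setminus\beta(1)$. Thus every cone of
$\Sigma$ in $\delta$ is positive and has $V_\tau=0$. Summing over the
three-dimensional cones of $\Sigma$ in $\delta$, with suitable signs, gives
\[
 \sum_{\beta'\subset\delta}\pm(dc)_{\beta'}=0\quad\text{in }N_\C.
\]
In the second case this is the identity $(ddc)_\delta=0$. In the first, the
interior two-dimensional cones cancel and $c$ vanishes on the boundary of
$\phi$. Every $\beta'\ne\beta$ in the sum has a generator on which $m>k$, so
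$(dc)_{\beta'}=0$ by the maximality of $k$. Hence $(dc)_\beta=0$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
Let $\cY\in\Def_\circ^Y(A)$. Since $H^1(Y,\cO_Y)=0$, \eqref{eq:flat} shows
that the blow-down $\cX=\Spec H^0(\cY,\cO_\cY)$ is a deformation of $X$. The
morphism $\cY\to\cX$ is an isomorphism over $X^\circ$. Blowing down is
therefore the morphism of Proposition~\ref{prop:smooth}, and it is surjective.

It remains to recover $\cY$ from $\cX$. Let $\omega^{[r]}_\cY$ be the direct
image on $\cY$ of $\omega_{\mathcal U/A}^{\otimes r}$, so that
$R(\cX)=\bigoplus_{r\ge0}H^0(\cY,\omega^{[r]}_\cY)$. On $Y^\circ$, local
triviality shows that $\omega^{[r]}_\cY$ is flat with reduction
$\cO(rK_Y)$. The sheaf $\cO_Y(rK_Y)$ is Cohen--Macaulay, since it is locally a
direct summand of the structure sheaf of a toric index-one cover. Let $W$ be
either $Y$ or an invariant affine chart of $Y$. For $r\ge0$ and $i=0,1$, we
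obtain
\[
 H^i(W^\circ,\cO(rK_Y))=H^i(W,\cO(rK_Y)),
\]
and this group vanishes for $i=1$ by Demazure's theorem
\cite[Theorem~9.2.3]{CLS}.

Apply \eqref{eq:flat} on $W^\circ$. For $W=Y$, it shows that $R(\cX)$ is flat
with reduction $R(X)$. For the affine charts, it shows that
$\omega^{[r]}_\cY$ is flat with reduction $\cO_Y(rK_Y)$ on all of $Y$. If
$rK_Y$ is Cartier and $r>0$, then $\omega^{[r]}_\cY$ is consequently an ample
line bundle on the proper $\cX$-scheme $\cY$, and its powers are the sheaves
$\omega^{[rk]}_\cY$. Hence $\cY=\Proj R(\cX)$, which also proves injectivity.
\end{proof}

When there are no nonsimplicial faces of dimension three, we can lift to the
$\Q$-factorial variety $Y'$.

\begin{proposition}\label{prop:simplicial}
Suppose all three-dimensional faces of $\sigma$ are simplicial. Then blowing
down is a smooth morphism from the functor of locally trivial deformations of
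$Y'$ to $\Def_\circ^X$.
\end{proposition}
\begin{proof}
As above, blowing down agrees with restriction to $X^\circ$. By
Lemma~\ref{lem:complex} and Corollary~\ref{cor:relative}, the map
$H^p(Y',\Theta)\to H^p(X^\circ,\Theta)$ is bijective for $p=1$ and injective
for $p=2$.
\end{proof}

\section{Smoothings and stacked triangulations}\label{sec:stacked}

In this section we derive necessary conditions for smoothability. From now
on, $X$ is smooth in codimension two.

\subsection{Families over complete bases}\label{subsec:complete}

Let $H$ be a complete local Noetherian $\C$-domain with residue field $\C$
and fraction field $\K$. Given a formal deformation $(X_k)$ of $X$ over $H$,
put
\[
 \cA=\varprojlim_k\widehat\cO_{X_k,0},\qquad \cX=\Spec\cA.
\]
We call $\cX$ a \emph{smoothing} if its generic fibre $\cX_\K$ is regular.

If the singularity is isolated, then $X$, its completion at $0$, and its
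analytic germ have the same hull. The nonsmooth locus of $\cX$ is finite over
$H$ and commutes with base change. Its image is the \emph{discriminant}, and
$\cX$ is a smoothing exactly when the discriminant is not all of $\Spec H$.
In particular, $X$ is smoothable exactly when it has a smoothing over
$\C[[t]]$. See \cite{ArtinLectures} for these facts.

Let $W$ be $Y$ or $Y'$, and suppose that $(X_k)$ is the blow-down of a formal
deformation of $W$. Since $H^2(W,\cO_W)=0$, every line bundle lifts.
Grothendieck's existence theorem \cite[III, 5.1.4 and 5.4.5]{EGA} gives a
projective morphism
\[
 \Pi:\cW\longrightarrow\cX,\qquad \Pi_*\cO_\cW=\cO_\cX,
\]
where $\cW$ is flat over $H$ with closed fibre
$W\times_X\Spec\widehat\cO_{X,0}$, and every line bundle on $W$ extends to
$\cW$. By flatness, $\Pi$ is an isomorphism near every point of the closed
fibre of $\cX$ over which $W\to X$ is an isomorphism. For an isolated
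singularity, it is therefore an isomorphism outside a closed subscheme of
$\cX$ that is finite over $H$.

\begin{lemma}\label{lem:persist}
Suppose that $H=\C[[t]]$ and that $\cX$ is a smoothing.
\begin{enumerate}
\item[(a)] The morphism $\Pi$ is an isomorphism over $t\ne0$.
\item[(b)] If the formal deformation of $W$ is locally trivial near a closed
point $y$ over $0$, then $W$ is smooth at $y$.
\item[(c)] If $W$ is smooth and $C\subset W$ is a smooth projective curve over
$0$, then $H^1(C,N_{C/W})\ne0$.
\item[(d)] Suppose the singularity is isolated. If $L$ is a line bundle on
$W$, $p\ge2$, and $H^{p-1}(W,L)=H^{p+1}(W,L)=0$, then $H^p(W,L)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The scheme $\cW$ is normal and integral, and all its closed points lie in the
closed fibre. The exceptional locus of $\Pi$ meets the closed fibre in a
subset of codimension at least two in that fibre, because $W\to X$ is small.
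Hence the exceptional locus contains no divisor. Since $\cX_\K$ is regular,
van der Waerden's purity theorem \cite[IV, 21.12.12]{EGA} gives (a).

In (b), we can choose compatible local trivializations, since automorphisms of
a trivial deformation are exponentials of derivations and therefore lift. Thus
$\widehat\cO_{\cW,y}\simeq\widehat\cO_{W,y}[[t]]$. By (a) and excellence,
this ring becomes regular after inverting $t$. Its localization at the prime
generated by $\mathfrak m_y$ is therefore regular. That localization is
faithfully flat over $\widehat\cO_{W,y}$, which proves (b).

If $H^1(C,N_{C/W})=0$, then $C$ lifts to all orders and hence to a closed
subscheme of $\cW$ that is flat and projective over $H$. Its generic fibre is
a projective curve in $\cW_\K$, which is affine by (a). This proves (c).

For (d), extend $L$ to $\cL$. The $\cA$-modules $H^i(\cW,\cL)$ are finite,
and for $i\ge1$ they are killed by a power of $t$, by (a). For $i\ge1$ the
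groups $H^i(W,L)$ have finite length and are unchanged by completion. Consider
the cohomology sequence of multiplication by $t$. The vanishing of
$H^{p-1}(W,L)$ makes $t$ injective on $H^p(\cW,\cL)$, so this module is zero.
The vanishing of $H^{p+1}(W,L)$ makes $t$ surjective on $H^{p+1}(\cW,\cL)$, so
that module is zero too. Hence $H^p(W,L)=0$.
\end{proof}

\begin{corollary}\label{cor:small}
Suppose that $X$ is smooth in codimension three and has a smoothing over
$\C[[t]]$. Then $Y'\to X$ is a small resolution, and the smoothing lifts to a
deformation of $Y'$.
\end{corollary}
\begin{proof}
Proposition~\ref{prop:simplicial} lifts the smoothing to a locally trivial
formal deformation of $Y'$. By Lemma~\ref{lem:persist}(b), $Y'$ is smooth at
its torus-fixed points, hence everywhere.
\end{proof}

\subsection{Induced subcomplexes}

Assume that the singularity is isolated and that $Y'$ is smooth. Regard
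$\Sigma'$ as a simplicial complex on the vertex set $\sigma(1)$. For
$I\subset\sigma(1)$, let $\Sigma'_I$ be the induced subcomplex, and put
$D_I=\sum_{v\in I}D_v$. The next lemma is an analogue of Hochster's formula
\cite{Hochster}.

\begin{lemma}\label{lem:hochster}
For $I\ne\varnothing$ and $p\ge1$, we have
$H^p(Y',\cO(-D_I))\simeq\widetilde H^{p-1}(\Sigma'_I,\C)$.
\end{lemma}
\begin{proof}
The divisor $D_I$ has simple normal crossings. Hence $\cO(-D_I)$ is resolved
by the complex whose $p$th term is the sum of the structure sheaves of the
orbit closures $\overline{O(\tau)}$, for the $p$-dimensional cones
$\tau\in\Sigma'$ with $\tau(1)\subset I$. The fan of each orbit closure has
convex support. Its structure sheaf therefore has no higher cohomology, and
its sections are $\C[\sigma^\vee\cap\tau^\perp\cap M]$. It follows that
\[
 H^p(Y',\cO(-D_I))
 \simeq\bigoplus_{u\in\sigma^\vee\cap M}
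 \widetilde H^{p-1}(\Sigma'_{I\cap u^\perp},\C).
\]
For $u\ne0$, the set $I\cap u^\perp$ lies in a proper face of $\sigma$. That
face is smooth and belongs to $\Sigma'$, so $\Sigma'_{I\cap u^\perp}$ is a
simplex or is empty. Only $u=0$ contributes for $p\ge1$.
\end{proof}

\begin{proposition}\label{prop:necessary}
Suppose that $n\ge4$ and that $X$ is a smoothable isolated singularity. Then
$\Sigma'$ is unimodular and stacked, and none of its wall relations has all
coefficients equal to one.
\end{proposition}
\begin{proof}
By Corollary~\ref{cor:small}, $Y'$ is smooth and a smoothing lifts to it.
Lemmas~\ref{lem:persist}(d) and~\ref{lem:hochster} show that no induced
subcomplex $\Sigma'_I$ is a sphere of positive dimension.

If $I$ were a minimal nonface with $|I|\ge3$, then $\Sigma'_I$ would be a
sphere of dimension $|I|-2$. Hence all minimal nonfaces have two elements. In
a complex with this property, the link of every face is an induced
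subcomplex. The link of an interior cone of codimension two is a circle, so
there is no such cone. Every interior cone of larger codimension is a face of
an interior cone of codimension two. Thus $\Sigma'$ is stacked.

A wall with $a_1=\cdots=a_{n-1}=1$ would give a rational curve with normal
bundle $\cO(-1)^{n-1}$, which is excluded by Lemma~\ref{lem:persist}(c).
\end{proof}

The combinatorial step in this proof is familiar from Fr\"oberg's description
of the Stanley--Reisner rings with a two-linear resolution \cite{Froberg}.

\section{Smoothing components}\label{sec:components}

In this section $X$ has an isolated singularity and $n\ge3$. We prove the
existence of smoothings and complete the classification.

\subsection{Removing the exceptional curves}

Curves whose normal bundle has negative Euler characteristic should disappear
in a general deformation. This principle is classical for surfaces and
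threefolds; compare \cite{ArtinBrieskorn,Friedman}. We need it on each
component of a base that may be singular.

\begin{proposition}\label{prop:remove}
Suppose that $Y$ is Gorenstein with at most isolated singularities, that
$\dim\pi^{-1}(0)\le1$, and that $K_Y\cdot C\ge n-2$ for every curve
$C\subset\pi^{-1}(0)$. Let $Z=\Spec H$ be an irreducible component of the
reduced miniversal base of $X$, and let $\Pi:\cY\to\cX$ be the family over $Z$
given by Theorem~\ref{thm:lifting}. If $\cY_\K$ is regular, then $Z$ is a
smoothing component.
\end{proposition}
\begin{proof}
We first add parameters so that the Kodaira--Spencer classes generate the
first cohomology of the relative tangent sheaf. We then show that the generic
fibre of the enlarged family contains no projective curve. Throughout,
differentials and derivations are continuous on the complete local ring of
the total space of the singularity, so they form coherent sheaves. Write
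$\Theta=\Theta_{\cY/H}$.

Since $\dim\pi^{-1}(0)\le1$, a sufficiently ample line bundle on $\cY$ has two
sections with no common zero. Thus $\cY$ is a union of two affine open sets
$U_0,U_1$, and $H^2$ vanishes for coherent sheaves. The module
$H^1(\cY,\Theta)$ is finite over $H$, because $\Pi$ is an isomorphism outside
a subscheme finite over $H$. Represent generators by derivations
$\theta_1,\ldots,\theta_s$ on $U_0\cap U_1$.

Put $H'=H[[t_1,\ldots,t_s]]$, with fraction field $\K'$, and let
$J=(t_1,\ldots,t_s)$. Over each $H'/J^k$, glue the trivial deformations of
$U_0$ and $U_1$ by $\exp(\sum_it_i\theta_i)$. We have
$H^1(\cY,\cO)=H^2(\cY,\cO)=0$, so these families blow down and algebraize as
in Subsection~\ref{subsec:complete}. We obtain a family $\Pi':\cY'\to\cX'$
over $H'$ that reduces to $\Pi$ modulo $J$. By versality, the inclusion of $Z$
in the miniversal base extends to a classifying map for $\cX'$. The closure
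of its image is irreducible and contains the component $Z$, so it equals $Z$.
It therefore suffices to prove that $\cX'$ is a smoothing.

Let $\Theta'=\Theta_{\cY'/H'}$. The gluing is locally trivial in the
variables $t_i$. Hence $\Theta'/J\Theta'=\Theta$, and $\partial/\partial t_i$
lifts locally to $\cY'$. These two assertions concern coherent sheaves and
can be checked on the $J$-adic completion. The differences of the local lifts
define a class $\kappa_i\in H^1(\cY',\Theta')$ that reduces to
$\pm[\theta_i]$. Since $H^1$ is right exact, Nakayama's lemma gives
\begin{equation}\label{eq:generate}
 H^1(\cY',\Theta')=H'\kappa_1+\cdots+H'\kappa_s.
\end{equation}
The nonsmooth locus of $\cY'$ is finite over $H'$, and its image does not
contain $V(J)$. Thus $\cY'_{\K'}$ is regular. On it, $\Theta'$ is locally free
of rank $n$, with determinant dual to the relative dualizing sheaf $\omega$.
The sheaf $\omega$ is invertible on $\cY'$ and restricts to $\cO(K_Y)$.

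Suppose that $\Pi'$ contracts an integral curve in $\cY'_{\K'}$. Let
$f:C\to\cY'_{\K'}$ be its normalization, a smooth projective curve over $\K'$,
and put
\[
 \cN=\operatorname{coker}(\Theta_{C/\K'}\to f^*\Theta').
\]
The map $\Theta'\to f_*\cN$ on $\cY'_{\K'}$ has a cokernel of finite support.
Since $H^2$ vanishes, the induced map on $H^1$ is surjective. By
\eqref{eq:generate}, the images of the $\kappa_i$ span $H^1(C,\cN)$.

These images are zero. Indeed, $\partial/\partial t_i$ also lifts locally to
the smooth curve $C$. Comparing a local lift to $C$ with a local lift to
$\cY'$ gives an $H'$-linear derivation $\cO_{\cY'}\to f_*\cO_C$. It factors
through the first-order neighbourhood of the closure of $f(C)$, which is of
finite type over $H'$. It is thus a local section of $f^*\Theta'$. The images
of these sections in $\cN$ form a cochain whose coboundary represents the
image of $\kappa_i$. Hence $H^1(C,\cN)=0$.

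Let $e$ be the number of geometric components of $C$. Each of them
specializes to a nonzero effective cycle on $\pi^{-1}(0)$, so
$\deg f^*\omega\ge e(n-2)$. Riemann--Roch gives
\[
 \chi(C,\cN)=-\deg f^*\omega+(n-3)\chi(C,\cO_C)
 \le-e(n-2)+e(n-3)<0,
\]
which contradicts $H^1(C,\cN)=0$. Therefore $\Pi'$ is finite on the generic
fibre. As $\Pi'_*\cO=\cO$, it is an isomorphism there, and $\cX'_{\K'}$ is
regular.
\end{proof}

\subsection{The classification}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
Proposition~\ref{prop:necessary} shows that (a) implies (b).

Assume (b), and consider a wall relation \eqref{eq:wall}. For each $j$, the
cone spanned by the $y_i$ with $i\ne j$ lies in the boundary of $\sigma$. It
is a face of $\sigma$, because all proper faces are simplicial. The image of
$\sigma$ in the quotient by this face is strongly convex. It contains the
nonzero images of $x,x',y_j$, which satisfy $\bar x+\bar x'=a_j\bar y_j$.
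Hence $a_j\ge1$. Since not all $a_j$ equal one, we get $\sum_ja_j\ge n$, and
the curve of the wall has canonical degree at least $n-2$. The canonical
divisor of the triangulation is therefore ample, so the triangulation is
$\Sigma$. Its only interior cones are walls and maximal cones, and (c) follows.

Assume (c). Theorem~\ref{thm:lifting} gives $\Def^X\simeq\Def^Y$, and
$H^2(Y,\Theta_Y)=0$ because the fibres of $\pi$ have dimension at most one.
Thus the miniversal base is smooth of dimension $h^1(Y,\Theta_Y)$. It is a
smoothing component by Proposition~\ref{prop:remove}, which proves (a).

Finally, take an analytic one-parameter smoothing, and let $\cY\to\cX$ be the
associated family over $\C[[t]]$. The completion of the relative dualizing
module of the smoothing is $H^0(\cY,\omega_{\cY/\C[[t]]})$. The ample divisor
$K_Y$ on the smooth toric variety $Y$ is very ample over $X$, and its sections
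lift by Theorem~\ref{thm:lifting}. Hence $\cY$ is the blow-up of $\cX$ in this
module. Blowing up commutes with completion, so the analytic blow-up of the
relative dualizing sheaf is a simultaneous resolution with central fibre $Y$.
It does not change the smooth fibres. By Ehresmann's theorem, the Milnor fibre
is diffeomorphic to the preimage in $Y$ of a small ball, which retracts onto
$\pi^{-1}(0)$. Each wall cuts $\sigma$ into two cones, so the dual graph of
the triangulation is a tree, with $|\sigma(1)|-n$ edges. Consequently
$\pi^{-1}(0)$ is homotopy equivalent to a bouquet of that many two-spheres.
\end{proof}

For threefolds we use the following result of Altmann
\cite[Sections~2 and~8]{AltmannVersal}. Let $F$ be a lattice polygon with
primitive edges, placed at height one, and let $X_F$ be the toric variety of
the cone over $F$. The components of the reduced miniversal base of $X_F$ are
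smooth, and they correspond to the maximal Minkowski decompositions of $F$
into lattice summands. The singularities of the general fibre over a
component are those of the cones over the summands. Hence the smoothing
components correspond to the decompositions into primitive segments and
unimodular triangles.

\begin{proof}[Proof of Theorem~\ref{thm:three}]
For a bounded facet $F$ of $\Gamma$, let $X_F$ be the corresponding affine
chart of $Y$. Suppose that $X$ is smoothable, and lift a smoothing to $Y$ by
Theorem~\ref{thm:lifting}. The lift is locally trivial on $Y^\circ$. The
orbits of $Y^\circ\setminus X^\circ$ lie over $0$, so
Lemma~\ref{lem:persist}(b) shows that $Y^\circ$ is smooth. If some $F$ were
not at lattice distance one, then $X_F$ would be singular, and it would be
rigid by Lemma~\ref{lem:local}(a). This again contradicts
Lemma~\ref{lem:persist}(b). Thus every $F$ is at distance one and has
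primitive edges.

Now assume only these two conditions on the facets. Then $Y$ is Gorenstein
with isolated singularities. Since $\pi$ is small and $K_Y$ is an ample
Cartier divisor, the hypotheses on $Y$ in Proposition~\ref{prop:remove} hold.
Consider
\[
 \Def^X\simeq\Def^Y\longrightarrow\prod_F\Def^{X_F}.
\]
The obstruction to gluing local liftings lies in $H^2(Y,\Theta_Y)=0$, so this
morphism is smooth. The hull of $X$ is therefore a power series ring over the
completed tensor product of the hulls of the $X_F$. Its reduced components $Z$
correspond to tuples $(Z_F)$ of reduced components of the local bases.

The generic fibre of $\cY$ over $Z$ is regular exactly when every $Z_F$ is a
smoothing component. In that case $Z$ is a smoothing component by
Proposition~\ref{prop:remove}. Conversely, if $Z$ is a smoothing component,
apply Lemma~\ref{lem:persist}(a) to an arc in $Z$ not contained in the
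discriminant. It shows that the induced deformations of all $X_F$ are
smoothings, so every $Z_F$ is a smoothing component. Altmann's theorem now
gives both assertions.
\end{proof}

\begin{example}\label{ex:smoothing}
The singularity of Example~\ref{ex:star} is smoothable for every $n\ge3$, and
it has exactly one smoothing component. For $n\ge4$, its Milnor fibre is
homotopy equivalent to a bouquet of $n$ two-spheres.

No single ray of degrees suffices to smooth it. The space $H^1(C_i,N_{C_i/Y})$
is concentrated in the degrees $-(e_i^*+e_k^*)$ with $k\ne i$. Since $n\ge3$,
for every primitive $m$ there is an index $i$ such that none of these degrees
is a multiple of $m$. By Theorem~\ref{thm:lifting}, the universal equivariant
family of \cite{Filip} in the degrees $-jm$ lifts equivariantly to $Y$. The
obstructions to lifting $C_i$ equivariantly lie in the degrees $-jm$ of
$H^1(C_i,N_{C_i/Y})$, so they vanish. Thus $C_i$ lifts over the whole base,
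and by Lemma~\ref{lem:persist}(a) the family contains no smoothing.

Now replace $x_1$ by $e_2+\cdots+e_n-e_1$. The same cones give a unimodular
stacked triangulation; the facets containing the new generator have normals
$e_1^*+e_j^*$. One wall relation now has all coefficients equal to one. For
$n\ge4$ the triangulation is still $\Sigma$, and Theorem~\ref{thm:higher}
shows that the singularity is not smoothable. It is not rigid either, since
$H^1(Y,\Theta_Y)$ surjects onto $H^1(C_2,N_{C_2/Y})\ne0$. For $n=3$, the two
cones adjacent to that wall merge into the cone over a unit square, and
Theorem~\ref{thm:three} gives exactly one smoothing component.
\end{example}

\end{document}
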